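\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}
\newtheorem{Defi}[theo]{Definition}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{question}[theo]{Question}
\newtheorem{example}[theo]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\ess}{\operatorname{ess}}

\title{Small points of real sections of abelian fibrations\\ and Zhang's conjecture on regulators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
Let $A\rightarrow B$ be a non-isotrivial abelian scheme over a curve, defined over a number field, whose geometric generic fiber is simple of dimension $g\geq 2$. S.~Zhang conjectured in 1998 that the regulator of a group of sections, specialized at $b\in B(\Qb)$, is bounded away from $0$ outside a finite set of points $b$. We disprove this in every dimension $g\geq2$. The conjecture fails for the Mordell--Weil lattice of every family which has real multiplication by a field of degree $g$ and a non-torsion section. For these families we determine exactly the groups of sections for which it holds. We also prove it, in any rank, for sections which are independent over the endomorphism ring, provided the generic fiber has Picard number at least $2$.
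\end{abstract}

\section{Introduction}
\subsection{Real sections and the main result}
Voisin \cite{voisin} asked when the torsion points of a section of an abelian fibration are dense in the base. Her motivation came from the Chow ring of hyper-K\"ahler manifolds. After the work of Andr\'e--Corvaja--Zannier \cite{ACZ} and Gao \cite{gao} on the Betti map, the question was settled by Gao and Habegger \cite{GH}. Over a curve, a non-torsion section of a non-isotrivial elliptic fibration has infinitely many torsion points. If instead the generic fiber is simple of dimension $\geq2$, it has only finitely many, by Masser and Zannier \cite{MZ}.

Much less is known when torsion points are replaced by points of small height. We study this problem for real linear combinations of sections, which appear as soon as one wants a statement uniform in the Mordell--Weil group.

Throughout the paper, $K\subset\C$ is a number field, $B$ is a smooth geometrically connected curve over $K$, and $\phi:A\rightarrow B$ is an abelian scheme of relative dimension $g\geq 2$. We assume that $\phi$ is \emph{not isotrivial} and that its geometric generic fiber is \emph{simple}. The finiteness statements we consider do not change if we shrink $B$, enlarge $K$ or pass to a finite cover of $B$. So we also assume that $K$ has no real place and that all endomorphisms of the geometric generic fiber are defined over $B$. Put
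$$D={\rm End}(A/B)\otimes\Q,\qquad M=A(B)\otimes \Q .$$
Then $D$ is a division algebra and $M$ is a finite dimensional $D$-vector space. We fix a symmetric, rigidified, relatively ample line bundle $L$ on $A$. It defines N\'eron--Tate heights $\hat h$ on the fibers and a Rosati involution $u\mapsto u^\dagger$ on $D$.

We call the elements of $M_\R=M\otimes\R$ \emph{real sections}. A real section $Q$ has a value $Q(b)\in A_b(\Qb)\otimes\R$ at each $b\in B(\Qb)$, and the quadratic form $\hat h$ extends to this vector space. We say that $Q$ \emph{has small points} if $\hat h(Q(b_k))\rightarrow0$ for some sequence of distinct points $b_k\in B(\Qb)$.

\begin{question}\label{question}
Which nonzero real sections have small points?
\end{question}

The relative Bogomolov conjecture \cite{zhang}, \cite{DGH} predicts that no nonzero element of $M$ does. Its analogue for products of elliptic fibrations was proved by DeMarco and Mavraki \cite{DM1}, and by K\"uhne \cite{kuhne} over bases of any dimension. Real sections can behave differently, because they need not involve all the directions of the fiber. To make this precise, recall that $D_\R=D\otimes\R$ is an algebra with a positive involution. Each of its left ideals is therefore generated by a unique symmetric idempotent.

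\begin{Defi}
For $Q\in M_\R$, let $e_Q\in D_\R$ be the symmetric idempotent such that
$$\{u\in D_\R,\ uQ=0\}=D_\R(1-e_Q).$$
The \emph{rank} of $Q$ is the complex dimension of $e_Q\,{\rm Lie}\,A_b$, $b\in B(\C)$. A nonzero real section $Q$ is \emph{primitive} if $e_Q$ is not a sum of two nonzero orthogonal idempotents.
\end{Defi}

Nonzero elements of $M$ have rank $g$, and real sections of rank $1$ are primitive. Our main result is:

\begin{theo}\label{theomain}
Let $Q$ be a nonzero real section.

(i) If $Q$ has rank $1$, then $Q$ has small points.

(ii) If $Q$ is not primitive, then $Q$ does not have small points.
\end{theo}

This answers Question \ref{question} completely when $A$ has real multiplication by a field of degree $g$. We have no result for primitive sections of rank $\geq2$, which we expect not to have small points. In particular, we do not settle the relative Bogomolov conjecture when the generic fiber has Picard number $1$.

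The proof attaches to $Q$ an arithmetic self-intersection number, whose vanishing is equivalent to the existence of small points. This way of handling real sections, and the use of the Hodge index theorem in (ii), come from the work of DeMarco and Mavraki on elliptic surfaces \cite{DM2}. The splitting of heights by real endomorphisms goes back to Bertrand \cite{bertrand}, and real homomorphisms are a basic tool of Habegger \cite{habegger} and Ge \cite{ge}. For (i), we let a one-parameter subgroup of $D_\R^\times$ act on intersection numbers on the total space of $A$.

For (ii), we have to distinguish two Betti forms. We do this by separating holomorphic and antiholomorphic variables, as in \cite{ACZ} and \cite[Section 3]{voisin}, and by applying the following theorem of Andr\'e. Fix $b_0\in B(\C)$ and let $V=H_1(A_{b_0},\R)$. Given sections $P_1,\ldots,P_s$, analytic continuation of their logarithms defines a monodromy group $\Gamma\subset V^s\rtimes {\rm Sp}(V)$.

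\begin{theo}\label{theoandre} (Andr\'e \cite{andre}, see also \cite{ACZ})
If $P_1,\ldots,P_s$ are linearly independent over $D$, the Zariski closure of $\Gamma$ contains the group of translations $V^s$.
\end{theo}

\subsection{An application to Zhang's conjecture}
Let $\Lambda\subset A(B)$ be a torsion-free subgroup with basis $P_1,\ldots,P_r$. Its regulator at $b\in B(\Qb)$ is
$$R_\Lambda(b)=\det\big(\langle P_i(b),P_j(b)\rangle\big)_{i,j},$$
where $\langle\,,\,\rangle$ is the N\'eron--Tate pairing. Zhang proposed the following in his ICM address \cite{zhang}. We use the formulation given in \cite[Conjecture 1.1]{ge}.

\begin{conj}\label{conjzhang}
For an abelian scheme over a curve with geometrically simple generic fiber of dimension $\geq2$, and for any $\Lambda$, there is an $\epsilon>0$ such that the set $\{b\in B(\Qb),\ R_\Lambda(b)<\epsilon\}$ is finite.
\end{conj}

In our setting this set has bounded height for small $\epsilon$ \cite[Theorem B]{ge}. Moreover $R_\Lambda$ has only finitely many zeros, by Barroero and Capuano \cite{BC}; see \cite{BCGT} for higher dimensional bases. The conjecture is nevertheless false. We say that $A$ is of \emph{Hilbert--Blumenthal type} if $D$ contains a totally real field $E$ of degree $g$.

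\begin{theo}\label{theozhang}
(a) Assume that $A$ is of Hilbert--Blumenthal type. Then Conjecture \ref{conjzhang} fails for every $\Lambda$ such that $\Lambda_\Q$ contains a nonzero $E$-subspace of $M$. In particular, if $M\neq0$, it fails for every $\Lambda$ of finite index in $A(B)$.

(b) Under the same assumption, Conjecture \ref{conjzhang} holds for $\Lambda$ if and only if $\Lambda_\R$ contains no real section of rank $1$. If $D=E$, this means that $\Lambda_\Q$ contains no nonzero $E$-subspace.

(c) Assume only that the generic fiber of $A$ has Picard number $\geq2$. Then Conjecture \ref{conjzhang} holds whenever $P_1,\ldots,P_r$ are linearly independent over $D$.
\end{theo}

Part (a) gives counterexamples in every dimension $g\geq2$, and Example \ref{exexplicit} is an explicit one with $g=r=2$. By \cite{BC}, the small regulators so obtained are nonzero, with finitely many exceptions. They are thus not explained by linear relations between the specialized sections.

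For ordinary sections, the method gives the exact order of magnitude of the essential minimum
$$\ess(Q)=\inf\{T\in\R,\ \hat h(Q(b))\leq T\ \text{for infinitely many } b\in B(\Qb)\}.$$
Let $\delta$ be the N\'eron--Tate height of the generic fiber over the function field $\Qb(B)$. It is a positive definite quadratic form on $M_\R$, since $A$ has no fixed part. If $D=E$, each $P\in M_\R$ is the sum of its components $P_\sigma$ in the eigenspaces $M_\sigma$ of $E$, indexed by the embeddings $\sigma:E\rightarrow\R$.

\begin{prop}\label{proess}
Assume that $D=E$ is totally real of degree $g$. Let $\delta_2(P)$ be the second largest of the $g$ numbers $\delta(P_\sigma)$. There is a constant $c>0$ such that for every non-torsion section $P\in A(B)$,
$$c^{-1}\delta_2(P)\leq \ess(P)\leq c\,\delta_2(P).$$
\end{prop}

Section \ref{secappli} deduces Theorem \ref{theozhang} from Theorem \ref{theomain} and gives the examples. Section \ref{secadelic} translates Question \ref{question} into intersection theory. The two parts of Theorem \ref{theomain} are proved in Sections \ref{secrankone} and \ref{secnonprim}, and Proposition \ref{proess} in Section \ref{secess}.

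\section{Application of Theorem \ref{theomain} to Zhang's conjecture\label{secappli}}
Let $h\geq0$ be a Weil height on $B(\Qb)$ associated with a divisor of degree $1$ on the smooth completion of $B$. By Silverman \cite{silverman}, every section $P$ satisfies $\hat h(P(b))=O(h(b)+1)$, and $\hat h(P(b))/h(b)\rightarrow\delta(P)$ when $h(b)\rightarrow\infty$. As $M$ is finite dimensional and $\delta$ is positive definite, there is a constant $c$ such that
\begin{equation}\label{eqsilverman}
c^{-1}\delta(Q)\,(h(b)-c)\ \leq\ \hat h(Q(b))\ \leq\ c\,\delta(Q)\,(h(b)+1)
\end{equation}
for all $Q\in M_\R$ and $b\in B(\Qb)$.

\begin{lemm}\label{lereg}
Conjecture \ref{conjzhang} fails for $\Lambda$ if and only if some nonzero $Q\in\Lambda_\R$ has small points.
\end{lemm}
\begin{proof}
The number $R_\Lambda(b)$ is the determinant of the positive semidefinite form $Q\mapsto\hat h(Q(b))$ on $\Lambda_\R$. Let $(b_k)$ be a sequence of distinct points. Suppose that $R_\Lambda(b_k)\rightarrow0$, or that $\hat h(Q(b_k))\rightarrow0$ for some nonzero $Q\in\Lambda_\R$. In both cases the first inequality in (\ref{eqsilverman}) shows that $h(b_k)$ is bounded. By the second one, the corresponding forms are bounded, so they converge along a subsequence. The limit form is positive semidefinite. Its determinant is therefore zero if and only if it vanishes on a nonzero vector, which proves both implications.
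\end{proof}

\begin{proof}[Proof of Theorem \ref{theozhang}]
(a) Let $f_\sigma$ be the primitive idempotents of $E\otimes\R\cong\R^g$. Since $H_1(A_b,\Q)$ has dimension $2$ over $E$, each $f_\sigma$ has complex rank $1$ on ${\rm Lie}\,A_b$. Suppose that $0\neq EP\subset\Lambda_\Q$. Then $Q=f_\sigma P$ is a nonzero element of $\Lambda_\R$ killed by $1-f_\sigma$. Hence $(1-f_\sigma)e_Q=0$, so $Q$ has rank $1$. We conclude by Theorem \ref{theomain}(i) and Lemma \ref{lereg}.

(b) The $f_\sigma$ have rank $1$, so they are primitive in $D_\R$, and their sum is $1$. As $D_\R$ is semisimple, every primitive idempotent is conjugate to one of them. Thus a real section is primitive if and only if it has rank $1$. The first assertion now follows from Theorem \ref{theomain} and Lemma \ref{lereg}.

Let $D=E$. By the proof of (a), it remains to show that if $Q\in\Lambda_\R$ has rank $1$, then $\Lambda_\Q$ contains a nonzero $E$-subspace. The largest $E$-subspace of $\Lambda_\Q$ is $W=\bigcap_\alpha\alpha^{-1}\Lambda_\Q$, where $\alpha$ runs through a $\Q$-basis of $E$. The section $Q$ lies in a single eigenspace $M_\sigma$, so $\alpha Q=\sigma(\alpha)Q\in\Lambda_\R$ for every $\alpha$. Hence $Q\in W\otimes\R$ and $W\neq0$.

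(c) The $P_i$ form a basis of a free $D_\R$-module, so $e_Q=1$ for every nonzero $Q\in\Lambda_\R$. The Picard number is the dimension of the space of symmetric elements of $D_\R$. If it is $\geq2$, some symmetric element is not a scalar, and its spectral projectors decompose $1$. So no nonzero element of $\Lambda_\R$ is primitive, and we conclude by Theorem \ref{theomain}(ii) and Lemma \ref{lereg}.
\end{proof}

\begin{example}{\rm
Let $E$ be any totally real field of degree $g\geq2$. In a Hilbert modular variety for $E$ which carries a universal family, choose a curve over $\Qb$ through a point with simple fiber. The family induced on its normalization is not isotrivial and has simple geometric generic fiber. It acquires a non-torsion section after a finite base change, and then Theorem \ref{theozhang}(a) applies.}
\end{example}

\begin{example}\label{exexplicit}{\rm
Let $A$ be the Jacobian of the family of genus $2$ curves
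$$y^2=x^5-5x^3+5x+t^2,\qquad t^4\neq4 .$$
Put $\xi=2\sin(2\pi/5)$, which is a root of $x^4-5x^2+5$, and
$$P_1=(0,t)-\infty,\qquad P_2=(\xi,t)+(-\xi,t)-2\infty .$$
We claim that Conjecture \ref{conjzhang} fails for $\Lambda=\mathbb{Z}P_1+\mathbb{Z}P_2$.

The curve is the quotient of $y^2=w^5+w^{-5}+t^2$ by $w\mapsto w^{-1}$, with $x=w+w^{-1}$. For $\zeta=e^{2\pi i/5}$, the automorphism $w\mapsto\zeta w$ induces an endomorphism $\zeta+\zeta^{-1}$ of $A$, which generates $\Q(\sqrt5)$ (see \cite{TTV}). It sends $P_1$ to $P_2$.

For $t^2=2$ we get the nodal curve $y^2=(x+2)(x^2-x-1)^2$, so the family is not isotrivial. At $t=\infty$ it has potentially good reduction $y^2=x^5+1$. The Jacobian of this curve is simple, hence so is the geometric generic fiber. Finally, $P_1$ has order $2$ at $t=0$. If it were a torsion section, it would have order $2$ everywhere, which is not the case since $(0,t)$ is not a Weierstrass point for $t\neq0$. So $\Lambda_\Q=\Q(\sqrt5)P_1\neq0$, and Theorem \ref{theozhang}(a) applies.}
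\end{example}

\section{The arithmetic self-intersection of a real section\label{secadelic}}
We use the adelic line bundles of Yuan and Zhang \cite{YZ}, and we first state what we need from their theory. Let $X$ be a quasi-projective variety of dimension $n$ over $K$. The integrable adelic $\Q$-line bundles on $X$ form a $\Q$-vector space, containing a cone of nef elements which is stable under pull-back. They have height functions and an $(n+1)$-linear intersection form, both of which we normalize to be independent of $K$.

\begin{enumerate}
\item[(Y1)] (\cite[Section 4.1]{YZ}) The intersection form satisfies the projection formula. Intersection numbers are limits of intersection numbers of hermitian $\Q$-line bundles on projective models of $X$. For nef adelic line bundles, these hermitian line bundles can be chosen nef. In particular, products of nef classes are nonnegative.

\item[(Y2)] (\cite[Section 5.2]{YZ}) If $H$ and $H'$ are nef and $H'^{\,n+1}>0$, then for $m\gg0$ some positive multiple of $mH'-H$ is effective. Thus $mH'-H$ has nonnegative intersection with any $n$ nef classes.

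\item[(Y3)] (\cite[Section 5.3]{YZ}) If $X$ is a curve and $N$ is nef of positive degree, the essential minimum of its height function lies between $N^2/(2\deg N)$ and $N^2/\deg N$.

\item[(Y4)] (\cite[Section 6.1]{YZ}) A symmetric rigidified line bundle on an abelian scheme has a canonical integrable adelic extension, given by Tate's limit. This extension is additive and compatible with pull-back by homomorphisms. It is nef if the bundle is relatively ample. Its height function is the N\'eron--Tate height, and its curvature is the Betti form.
\end{enumerate}

Let $\overline L$ be the canonical extension of $L$. For $P\in A(B)$, put $N_P=P^*\overline L$. This is a nef adelic line bundle on $B$, of degree $\delta(P)$, with height function $b\mapsto\hat h(P(b))$. By (Y4) and the parallelogram law on $A\times_BA$, the map $P\mapsto N_P$ is quadratic. It extends to a quadratic map $Q\mapsto N_Q$ on $M_\R$, whose values are real combinations of finitely many fixed integrable classes. In particular, $N_Q\cdot N_{Q'}$ is a polynomial function of $(Q,Q')$. As $M$ is dense in $M_\R$, we get
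\begin{equation}\label{eqnef}
N_Q\cdot N_{Q'}\geq0\qquad\text{for all }Q,\,Q'\in M_\R .
\end{equation}

\begin{prop}\label{procriterion}
For every nonzero $Q\in M_\R$, one has
$$\frac{N_Q^2}{2\delta(Q)}\ \leq\ \ess(Q)\ \leq\ \frac{N_Q^2}{\delta(Q)}.$$
In particular, $Q$ has small points if and only if $N_Q^2=0$.
\end{prop}
\begin{proof}
For $Q\in M$ this is (Y3), so it suffices to prove that $\ess$ is continuous on $M_\R\setminus\{0\}$. Let $Q$ vary in a compact subset. There are infinitely many points of bounded height $h$, so the second inequality in (\ref{eqsilverman}) bounds $\ess(Q)$ uniformly. By the first inequality, $\ess(Q)$ can then be computed using only the points with $h(b)\leq T$, for some $T$ independent of $Q$. For these points,
$$\big|\hat h(Q(b))^{1/2}-\hat h(Q'(b))^{1/2}\big|\leq \big(c\,(T+1)\,\delta(Q-Q')\big)^{1/2},$$
and continuity follows.
\end{proof}

We next record how endomorphisms act. The symmetric rigidified $\Q$-line bundles on $A$ correspond linearly to the symmetric elements $s\in D$. The bundle $L$ corresponds to $1$, and the relatively ample bundles correspond to the positive definite elements. Let $\Theta(s)$ be the canonical extension of the bundle attached to $s$, and extend $s\mapsto\Theta(s)$ by $\R$-linearity. For $u\in{\rm End}(A/B)$ and $P\in A(B)$, (Y4) gives
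\begin{equation}\label{eqtheta}
u^*\Theta(s)=\Theta(u^\dagger su),\qquad N_{uP}=P^*\Theta(u^\dagger u).
\end{equation}
The second identity is polynomial in $u$, so it holds for all $u\in D_\R$. In particular $N_{eP}=P^*\Theta(e)$ for a symmetric idempotent $e\in D_\R$. Hence, if $e_1,\,e_2$ are orthogonal symmetric idempotents, we have
\begin{equation}\label{eqadd}
N_{(e_1+e_2)Q}=N_{e_1Q}+N_{e_2Q}
\end{equation}
for $Q\in A(B)$. Both sides being quadratic in $Q$, this holds for all $Q\in M_\R$.

\section{Real sections of rank one; proof of Theorem \ref{theomain}(i)\label{secrankone}}
The idea is to prove a vanishing on the total space $A$, where endomorphisms act, and then to restrict it to a section. Let $H_B$ be an ample hermitian line bundle on a projective model of $B$, and put
$$H'=\overline L+\phi^*H_B .$$
This class is nef. Since $\dim A=g+1$, intersection numbers on $A$ have $g+2$ factors. By the projection formula,
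$$H'^{\,g+2}\geq \overline L^{\,g}\cdot(\phi^*H_B)^2=\deg(L_b^g)\,H_B^2>0 .$$

\begin{lemm}\label{levanishing}
If $e\in D_\R$ is a symmetric idempotent of complex rank $1$ on ${\rm Lie}\,A_b$, then $\Theta(e)^2\cdot H'^{\,g}=0$.
\end{lemm}
\begin{proof}
A nonzero $u\in{\rm End}(A/B)$ is a finite morphism over $B$, of degree $\det(u\mid V)$. Let $s_1,\ldots,s_m$ be symmetric elements of $D_\R$ and let $j=g+2-m\geq0$. By (\ref{eqtheta}) and the projection formula,
$$\Theta(u^\dagger s_1u)\cdots\Theta(u^\dagger s_mu)\cdot(\phi^*H_B)^j=\det(u\mid V)\ \Theta(s_1)\cdots\Theta(s_m)\cdot(\phi^*H_B)^j .$$
Both sides are polynomial in $u$, so the equality holds for all $u\in D_\R$.

We apply it to $u=te+(1-e)$, $t\in\R$. Then $u^\dagger eu=t^2e$ and $u^\dagger(1-e)u=1-e$. Moreover $\det(u\mid V)=t^2$, because $eV$ has real dimension $2$. Therefore each number
$$I=\Theta(e)^k\cdot\Theta(1-e)^l\cdot(\phi^*H_B)^j,\qquad k+l+j=g+2,$$
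satisfies $t^{2k}I=t^2I$ for all $t$, and so vanishes unless $k=1$. Since $H'=\Theta(e)+\Theta(1-e)+\phi^*H_B$, the number $\Theta(e)^2\cdot H'^{\,g}$ is a sum of such terms with $k\geq2$.
\end{proof}

The restriction to a section is done with an inequality of B\'ezout type.

\begin{lemm}\label{lebezout}
For each $P\in A(B)$ there is a constant $C_P$ such that
$$(P^*\Theta)^2\leq C_P\ \Theta^2\cdot H'^{\,g}$$
for every nef adelic line bundle $\Theta$ on $A$.
\end{lemm}
\begin{proof}
Let $\mathcal{Y}_0$ be a projective model of $A$ over $\mathcal{O}_K$, with an ample hermitian line bundle $H$. Let $\mathcal{Y}\subset\mathcal{Y}_0$ be the closure of $P(B)$, which has codimension $g$. We construct integral subschemes
$$\mathcal{Y}_0\supset\mathcal{Y}_1\supset\cdots\supset\mathcal{Y}_g=\mathcal{Y}$$
inductively. Given $\mathcal{Y}_i$ with $i<g$, choose a section $s_i$ of a multiple of $H$ which vanishes on $\mathcal{Y}$ but not on $\mathcal{Y}_i$. Let $\mathcal{Y}_{i+1}$ be a component of its divisor on $\mathcal{Y}_i$ which contains $\mathcal{Y}$. We replace $H$ by a multiple and the $s_i$ by powers, and multiply the metric of $H$ by a small constant. Then $H$ is still nef, and all the $s_i$ are sections of $H$ of sup norm $\leq1$.

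Suppose first that $\Theta$ is a nef hermitian line bundle on a model of $A$ dominating $\mathcal{Y}_0$. We replace the $\mathcal{Y}_i$ by their strict transforms, which is possible since they all meet $A$. Then
$$\Theta^2\cdot H^{g-i}\cdot\mathcal{Y}_i\ \geq\ \Theta^2\cdot H^{g-i-1}\cdot\mathcal{Y}_{i+1}.$$
Indeed, if we compute the left hand side with the section $s_i$, the difference is the sum of two terms. One is an intersection number of nef classes on an effective cycle. The other is the integral of $-\log\|s_i\|\geq0$ against a positive measure.

Combining these inequalities gives $(P^*\Theta)^2\leq\Theta^2\cdot H^g$. By (Y1), this remains true for every nef adelic $\Theta$. Finally, choose $m$ as in (Y2). Replacing the factors $H$ by $mH'$ one at a time, we get $\Theta^2\cdot H^g\leq m^g\,\Theta^2\cdot H'^{\,g}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theomain}(i)]
Let $Q$ have rank $1$ and put $e=e_Q$. The element $e$ is symmetric and positive semidefinite, so it is a limit of positive definite symmetric elements $s\in D$. We apply Lemma \ref{lebezout} to the nef classes $\Theta(s)$ and pass to the limit. Together with (\ref{eqnef}) and Lemma \ref{levanishing}, this gives for every $P\in A(B)$
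$$0\leq N_{eP}^2=(P^*\Theta(e))^2\leq C_P\ \Theta(e)^2\cdot H'^{\,g}=0 .$$
The polynomial function $P\mapsto N_{eP}^2$ thus vanishes on a lattice of $M_\R$, hence everywhere. As $Q=eQ$, we obtain $N_Q^2=0$, and Proposition \ref{procriterion} shows that $Q$ has small points.
\end{proof}

\section{The non-primitive case; proof of Theorem \ref{theomain}(ii)\label{secnonprim}}
Let $Q$ be a nonzero real section which is not primitive. The algebra $e_QD_\R e_Q$ is stable under $\dagger$ and has a proper nonzero left ideal. This ideal is generated by a symmetric idempotent $e_1$. So $e_Q=e_1+e_2$, where $e_1,\,e_2$ are nonzero orthogonal symmetric idempotents. By definition of $e_Q$, the real sections $Q_i=e_iQ$ are nonzero. Let $\omega_i$ be the curvature of $N_{Q_i}$ on $B(\C)$, for the given embedding $K\subset\C$.

\subsection{Small points and Betti forms}
\begin{lemm}\label{lehodge}
If $Q$ has small points, then $\omega_1=c\,\omega_2$ for some constant $c>0$.
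\end{lemm}
\begin{proof}
By Proposition \ref{procriterion} and (\ref{eqadd}), we have $(N_{Q_1}+N_{Q_2})^2=0$. By (\ref{eqnef}), all the numbers $N_{Q_i}\cdot N_{Q_j}$ vanish. Hence the class
$$Z=N_{Q_1}/\delta(Q_1)-N_{Q_2}/\delta(Q_2)$$
has degree $0$ and satisfies $Z^2=0$.

The Hodge index theorem of Faltings and Hriljac \cite{faltings}, \cite{hriljac} says that
$$\Big(N-\frac{\deg N}{\deg H_B}H_B\Big)^2\leq0$$
for every hermitian line bundle $N$ on a projective model of $B$. By continuity, this extends to integrable adelic line bundles and to their real combinations. So the intersection form is negative semidefinite on classes of degree $0$, and $Z$ is orthogonal to all of them.

Let $f$ be a smooth real function with compact support on $B(\C)$. Equip the trivial bundle with the metric $\|1\|=e^{-f}$ at the given complex place, and with the trivial metric at the other places. Its intersection with $Z$ is a nonzero constant times
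$$\int_{B(\C)}f\,\big(\omega_1/\delta(Q_1)-\omega_2/\delta(Q_2)\big).$$
This integral thus vanishes for all $f$, which proves the lemma.
\end{proof}

\subsection{Local formulas and monodromy}
Let $\widetilde B$ be the universal cover of $B(\C)$. It is a disk, since the period map is not constant, and we denote by $x$ its coordinate. Choose sections $P_1,\ldots,P_s$ which form a $D$-basis of $M$, and choose their logarithms on $\widetilde B$. Let $G$ be the group of real points of the Zariski closure of their monodromy group $\Gamma$. The linear parts of the elements of $G$ commute with $D_\R$, and $V^s\subset G$ by Theorem \ref{theoandre}.

Write $Q=\sum_ju_jP_j$ with $u_j\in D_\R$. The common left annihilator of the $u_j$ is $D_\R(1-e_Q)$, so $\sum_ju_jD_\R=e_QD_\R$. Put $V_i=e_iV$. These spaces underlie mutually orthogonal polarized variations of real Hodge structure. We have homomorphisms
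$$G\rightarrow V_i\rtimes{\rm Sp}(V_i),\qquad ((v_j),\rho)\mapsto\Big(e_i\sum_ju_jv_j,\ \rho_{\mid V_i}\Big).$$
Since $\sum_ju_jV=e_QV=V_1\oplus V_2$, we obtain:
\begin{equation}\label{eqtransl}
\text{every translation of $V_1\oplus V_2$ is induced by an element of $G$.}
\end{equation}

Choose a real symplectic basis of $V_i$, and let $2g_i=\dim V_i$. Then $e_i\,{\rm Lie}\,A_x$ is identified with $\C^{g_i}$, in such a way that $(p,\beta)\in\R^{g_i}\times\R^{g_i}=V_i$ corresponds to $p+\tau_i(x)\beta$. Here $\tau_i$ is a holomorphic map to the Siegel half-space $\mathfrak{H}_{g_i}$. Put
$$z_i=e_i\sum_ju_j\log P_j:\ \widetilde B\rightarrow\C^{g_i}.$$
The holomorphic map $(\tau_i,z_i):\widetilde B\rightarrow\mathfrak{H}_{g_i}\times\C^{g_i}$ is $\Gamma$-equivariant for the usual action of $V_i\rtimes{\rm Sp}(V_i)$. We denote by $\xi_i(x)=(\tau_i,z_i,\tau_i',z_i')(x)$ the image of the tangent vector $\partial/\partial x$.

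For two tangent vectors $\xi=(\tau,z,\tau',z')$ and $\xi_0=(\tau_0,z_0,\tau_0',z_0')$, define
\begin{equation}\label{eqPhi}
\Phi(\xi,\xi_0)=2\sqrt{-1}\ {}^t(z'-\tau'\beta)\,(\tau-\overline{\tau_0})^{-1}\,(\overline{z_0'}-\overline{\tau_0'}\beta),
\end{equation}
where $\beta=(\tau-\overline{\tau_0})^{-1}(z-\overline{z_0})$. The matrix $\tau-\overline{\tau_0}$ lies in the Siegel half-space, so it is invertible. For $\xi=\xi_0$, the vector $\beta$ is real and
$$\Phi(\xi,\xi)={}^tw\,({\rm Im}\,\tau)^{-1}\,\overline w,\qquad w=z'-\tau'\beta .$$
This is the standard expression of the Betti form. The curvature of $N_P$ is given by this expression for ordinary sections $P$, hence for all real sections by bilinearity. The logarithm of $Q_i$ lies in the orthogonal summand $e_i\,{\rm Lie}\,A_x$. So, up to a universal positive constant,
\begin{equation}\label{eqomega}
\omega_i=\Phi(\xi_i(x),\xi_i(x))\ \sqrt{-1}\,dx\wedge d\overline x .
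\end{equation}

\subsection{The two Betti forms are not proportional}
In view of Lemma \ref{lehodge}, the next statement completes the proof of Theorem \ref{theomain}(ii).

\begin{prop}
There is no constant $c>0$ such that $\omega_1=c\,\omega_2$.
\end{prop}
\begin{proof}
Assume that there is one. By (\ref{eqomega}), the equality
\begin{equation}\label{eqxy}
\Phi(\xi_1(x),\xi_1(y))=c\,\Phi(\xi_2(x),\xi_2(y))
\end{equation}
holds for $x=y$. Both sides are holomorphic in $x$ and antiholomorphic in $y$, so it holds on all of $\widetilde B\times\widetilde B$.

We now let the monodromy act on the first variable only. For $\gamma\in\pi_1(B(\C))$, the tangent vector $\gamma\cdot\xi_i(x)$ is equal to $\xi_i(\gamma x)$ multiplied by the scalar $d(\gamma x)/dx$, which does not depend on $i$. As $\Phi$ is linear in $(\tau',z')$, equation (\ref{eqxy}) at the point $(\gamma x,x)$ gives
\begin{equation}\label{eqgamma}
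\Phi(\gamma\cdot\xi_1(x),\xi_1(x))=c\,\Phi(\gamma\cdot\xi_2(x),\xi_2(x))
\end{equation}
for all $\gamma\in\Gamma$. For fixed $x$, both sides are rational functions of $\gamma$ whose denominators do not vanish on $G$. Hence (\ref{eqgamma}) holds for all $\gamma\in G$.

By (\ref{eqtransl}), we can choose $\gamma$ acting trivially on the second factor, and on the first factor as the translation by an arbitrary $(p_0,\beta_0)\in V_1$. The right hand side of (\ref{eqgamma}) is then independent of $(p_0,\beta_0)$. Let us compute the left hand side, omitting the index $1$. The translation replaces $z$ by $z+p_0+\tau\beta_0$ and $z'$ by $z'+\tau'\beta_0$. So the vector $\beta$ of (\ref{eqPhi}) is replaced by $\beta+\theta$, where
$$\theta=(\tau-\overline\tau)^{-1}(p_0+\tau\beta_0).$$
The vector $\theta$ takes all values in $\C^{g_1}$, and $\theta+\overline\theta=\beta_0$. It follows that
$$\Phi(\gamma\cdot\xi,\xi)={}^t\big(w+\tau'\overline\theta\big)\,({\rm Im}\,\tau)^{-1}\,\big(\overline w-\overline{\tau'}\theta\big).$$
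This is independent of $\theta$. Its quadratic part is $-{}^t(\tau'\overline\theta)\,({\rm Im}\,\tau)^{-1}\,\overline{\tau'\overline\theta}$, and ${\rm Im}\,\tau$ is positive definite. Hence $\tau_1'(x)=0$ for all $x$. The same argument applies to $\tau_2$, so $\tau_1$ and $\tau_2$ are both constant.

Our assumption now reads $\|z_1'\|^2=c\,\|z_2'\|^2$ for constant hermitian norms. If holomorphic functions $f_k$ are linearly independent, so are the products $f_k\overline{f_l}$. The coordinates of $z_1'$ and $z_2'$ are therefore linearly dependent, which means that a nonzero linear form is constant on the image of $(z_1,z_2)$.

As the $\tau_i$ are constant, we can view $(z_1,z_2)$ as a $\Gamma$-equivariant map $\widetilde B\rightarrow V_1\oplus V_2$. We have shown that the real affine span of its image is a proper affine subspace. This subspace is invariant under $\Gamma$, hence under $G$, which contradicts (\ref{eqtransl}).
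\end{proof}

\section{Essential minima; proof of Proposition \ref{proess}\label{secess}}
We assume that $D=E$ is totally real of degree $g$. The Rosati involution is then trivial, so the idempotents $f_\sigma$ are symmetric. The nonzero elements of $M_\sigma$ have rank $1$. By Theorem \ref{theomain}(i) and Proposition \ref{procriterion}, we have $N_Q^2=0$ for $Q\in M_\sigma$. Using (\ref{eqadd}), we get for every $P\in M_\R$
\begin{equation}\label{eqsum}
N_P^2=\sum_{\sigma\neq\sigma'}N_{P_\sigma}\cdot N_{P_{\sigma'}},\qquad \delta(P)=\sum_\sigma\delta(P_\sigma).
\end{equation}

Let $\sigma\neq\sigma'$, and let $Q\in M_\sigma$ and $Q'\in M_{\sigma'}$ be nonzero. The real section $Q+Q'$ is not primitive. By Theorem \ref{theomain}(ii) and Proposition \ref{procriterion},
$$2\,N_Q\cdot N_{Q'}=N_{Q+Q'}^2>0 .$$
The function $N_Q\cdot N_{Q'}$ is continuous and quadratic in each variable. By compactness of the unit spheres, its ratio to $\delta(Q)\delta(Q')$ lies between two positive constants.

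Let $\delta_1(P)$ be the largest of the $\delta(P_\sigma)$. By (\ref{eqsum}), up to factors bounded above and below by positive constants, $N_P^2$ is equal to $\delta_1(P)\delta_2(P)$ and $\delta(P)$ is equal to $\delta_1(P)$. Proposition \ref{proess} now follows from Proposition \ref{procriterion}. \qed

\begin{rema}{\rm
By Dirichlet's theorem, ${\rm End}(A/B)$ contains a unit $\eta$ all of whose conjugates but one have absolute value $<1$. For a non-torsion section $P$, Proposition \ref{proess} shows that $\ess(\eta^kP)$ is positive for every $k$ but tends to $0$ as $k\rightarrow+\infty$. So each non-torsion section has a height gap, but there is no gap common to the whole Mordell--Weil group.}
\end{rema}

\begin{thebibliography}{99}
\bibitem{andre} Y. Andr\'e. Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, Compositio Math. 82 (1992), 1--24.
\bibitem{ACZ} Y. Andr\'e, P. Corvaja, U. Zannier. The Betti map associated to a section of an abelian scheme, Invent. Math. 222 (2020), 161--202.
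\bibitem{BC} F. Barroero, L. Capuano. Unlikely intersections in families of abelian varieties and the polynomial Pell equation, Proc. London Math. Soc. 120 (2020), 192--219.
\bibitem{BCGT} F. Barroero, L. Capuano, T. Ge, F. Tropeano. Degeneracy loci and unlikely intersections in abelian schemes, arXiv:2610.06518.
\bibitem{bertrand} D. Bertrand. Minimal heights and polarizations on group varieties, Duke Math. J. 80 (1995), 223--250.
\bibitem{DM1} L. DeMarco, N. M. Mavraki. Variation of canonical height and equidistribution, Amer. J. Math. 142 (2020), 443--473.
\bibitem{DM2} L. DeMarco, N. M. Mavraki. Elliptic surfaces and intersections of adelic $\mathbb{R}$-divisors, J. Eur. Math. Soc. 26 (2024).
\bibitem{DGH} V. Dimitrov, Z. Gao, P. Habegger. A consequence of the relative Bogomolov conjecture, J. Number Theory 230 (2022), 146--160.
\bibitem{faltings} G. Faltings. Calculus on arithmetic surfaces, Ann. of Math. 119 (1984), 387--424.
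\bibitem{gao} Z. Gao. Generic rank of Betti map and unlikely intersections, Compositio Math. 156 (2020), 2469--2509.
\bibitem{GH} Z. Gao, P. Habegger. The relative Manin--Mumford conjecture, arXiv:2303.05045.
\bibitem{ge} T. Ge. Intersecting subvarieties of abelian schemes with group subschemes I, arXiv:2411.16108.
\bibitem{habegger} P. Habegger. Intersecting subvarieties of abelian varieties with algebraic subgroups of complementary dimension, Invent. Math. 176 (2009), 405--447.
\bibitem{hriljac} P. Hriljac. Heights and Arakelov's intersection theory, Amer. J. Math. 107 (1985), 23--38.
\bibitem{kuhne} L. K\"uhne. The relative Bogomolov conjecture for fibered products of elliptic curves, J. Reine Angew. Math. 795 (2023).
\bibitem{MZ} D. Masser, U. Zannier. Torsion points, Pell's equation, and integration in elementary terms, Acta Math. 225 (2020), 227--313.
\bibitem{silverman} J. Silverman. Heights and the specialization map for families of abelian varieties, J. Reine Angew. Math. 342 (1983), 197--211.
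\bibitem{TTV} W. Tautz, J. Top, A. Verberkmoes. Explicit hyperelliptic curves with real multiplication and permutation polynomials, Canad. J. Math. 43 (1991), 1055--1064.
\bibitem{voisin} C. Voisin. Torsion points of sections of Lagrangian torus fibrations and the Chow ring of hyper-K\"ahler manifolds, arXiv:1603.04320.
\bibitem{YZ} X. Yuan, S.-W. Zhang. Adelic line bundles on quasi-projective varieties, arXiv:2105.13587.
\bibitem{zhang} S.-W. Zhang. Small points and Arakelov theory, in {\it Proceedings of the International Congress of Mathematicians} (Berlin, 1998), Vol. II, 217--225.
\end{thebibliography}
\end{document}
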